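# Exotic s-cobordisms with standard universal cover, and nonlinear pseudofree actions on the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** W. Chen conjectured that a smooth s-cobordism from an elliptic 3-manifold to itself is a product whenever its universal cover is a product. We disprove this for every elliptic 3-manifold whose fundamental group has order divisible by 4. As a consequence, the standard $S^4$ carries infinitely many smooth pseudofree actions of $\mathbb Z/4$ that are topologically linear but not smoothly linear. The same construction gives infinitely many exotic free involutions of the standard $K3$ surface.

## 1. Introduction

An elliptic 3-manifold is a quotient $Y=S^3/G$, where $G\subset SO(4)$ is finite and acts freely. Write $I=[0,1]$.

**Conjecture** (Chen [Ch1, Conjecture 1.1]). *A smooth s-cobordism of an elliptic 3-manifold to itself is smoothly a product if and only if its universal cover is smoothly a product.*

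A closely related question is whether every smooth, orientation-preserving, pseudofree cyclic action on the standard $S^4$ is smoothly linear; see [Ch2]. Here *pseudofree* means free outside a finite set. We answer both questions negatively.

**Theorem A.** *Let $Y=S^3/G$ with $4\mid |G|$. There are infinitely many pairwise non-diffeomorphic smooth cobordisms $W$ from $Y$ to $Y$ such that:*

1. *$W$ is homeomorphic to $Y\times I$ relative to the boundary, and in particular is an s-cobordism;*
2. *the universal cover of $W$ is diffeomorphic to $S^3\times I$ relative to the boundary;*
3. *$W$ is not diffeomorphic to $Y\times I$.*

The hypothesis holds for all lens spaces $L(4k,q)$ and for every elliptic 3-manifold with non-cyclic fundamental group. We make no claim about the remaining lens spaces.

**Theorem B.** *Let $G$ and $Y$ be as in Theorem A.*

1. *The standard $S^4$ carries infinitely many smooth $G$-actions that fix two points, are free elsewhere, and are topologically conjugate to the linear action on $S(\mathbb R^4\oplus\mathbb R)$. No two are smoothly conjugate, even up to an automorphism of $G$. None preserves a metric of positive scalar curvature, so none is smoothly linear.*
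2. *The manifold $S^1\times Y$ has infinitely many smooth structures that are covered by the standard $S^1\times S^3$ and admit no metric of positive scalar curvature.*

**Theorem C.** *Infinitely many pairwise non-diffeomorphic smooth manifolds are homeomorphic to the Enriques surface, are doubly covered by the standard $K3$ surface, and admit no Einstein metric.*

### Previous results

Cappell and Shaneson [CS] found topologically nontrivial s-cobordisms of elliptic 3-manifolds. They also proposed smooth candidates, and Akbulut [Ak] showed that the first of these has a product universal cover. Chen [Ch1] proved that symplectic s-cobordisms with the canonical contact boundary are products. His introduction surveys the problem and asks whether a product s-cobordism can have any exotic smooth structure.

The previously known nonlinear smooth actions on the standard $S^4$, as far as I know, either have 2-dimensional singular sets or reverse orientation. Examples are those of Giffen [Gi] and Fintushel–Stern [FS]. The involutions of $\mathbb{CP}^2$ and $S^4$ studied with real Seiberg–Witten theory in [Mi], [HKM] and [KPT] also fix surfaces.

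Exotic 4-spheres have recently been announced; see the account in [Ve]. Connected sum with the spheres described there would give non-product s-cobordisms. However, their punctures are asserted not to embed in $S^4$, so the universal covers would not be products. They therefore do not bear on Chen's conjecture, and we do not use them.

### Method

We follow the strategy of Şuvaina [Şu], which builds on Ue [Ue]. She constructs exotic actions on standard manifolds by modifying the quotient. Seiberg–Witten theory detects the modification, but the modification dissolves in the universal cover. Her dissolving arguments use $\mathbb{CP}^2$ or $S^2\times S^2$ summands.

We carry out this strategy without any second homology. We replace connected sum by a sum with a homology $S^1\times S^3$ along a circle of order 4. We detect the result with Miyazawa's real Seiberg–Witten degree [Mi], and the construction is modelled on his exotic projective planes. The main new step is the dissolving result, Proposition 3.1.

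The idea of varying the surgery circle in a mapping torus goes back to Plotnick [Pl]. Lemma 3.2 is in the tradition of the twisting arguments of Pao [Pa], Montesinos [Mo] and Gompf [Go].

Manifolds are smooth and oriented unless stated otherwise, and $\nu$ denotes an open tubular neighbourhood. We use freely that homotopic embedded 1-manifolds in a 4-manifold are isotopic. A circle has two framings up to isotopy, and hence two surgeries.

## 2. The building block

Let $\Sigma$ be the double cover of $S^3$ branched over the pretzel knot $P(-2,3,7)$, with covering involution $\tau$. We recall its standard description as the double cover of a Montesinos knot.

The manifold $\Sigma$ is the Brieskorn homology sphere $\Sigma(2,3,7)$. It has a circle action with base orbifold $S^2(2,3,7)$ and exceptional fibres $F_2,F_3,F_7$. The involution $\tau$ reverses the circle action. On the base it induces the reflection in a circle through the three cone points.

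Choose a base point $x_0\in\operatorname{Fix}\tau$ over the arc of that circle joining the cone points of orders 2 and 3. Put $\pi=\pi_1(\Sigma,x_0)$, and let $h\in\pi$ be the class of a regular fibre, which is central. Then
$$\Gamma:=\pi/\langle h\rangle=\langle a,b\mid a^2=b^3=(ab)^7=1\rangle,\qquad \tau_*a=a^{-1},\quad \tau_*b=b^{-1}.$$

Let
$$M=(\mathbb R\times\Sigma)\big/\big((s,x)\sim(s+1,\tau x)\big).$$
This is a homology $S^1\times S^3$. Its fundamental group is $\pi\rtimes\langle\mu\rangle$, where $\mu$ is the section through $x_0$. Choose a lift $v\in\pi$ of $ab$, and set
$$w=v\mu,\qquad g=v\,\tau_*(v).$$
Represent $w$ by an embedded circle and put $E=M\setminus\nu(w)$.

Let $M_k$ and $E_k$ be the $k$-fold cyclic covers of $M$ and $E$. Each $E_k$ is a homology $S^1\times D^3$ with boundary $S^1\times S^2$. For $k=2,4$ we have $M_k=S^1\times\Sigma$, and the circle factor represents $t=\mu^k$. The preimage of $w$ in $M_k$ is a single circle, of class
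$$w^k=t\,g^{k/2}. \tag{2.1}$$

Call $\gamma\in\pi$ *split* if its image in $\Gamma$ is the product of a conjugate of $b^{-1}$ and a conjugate of $a$. This property is invariant under conjugation.

**Lemma 2.1.** *Both $g$ and $g^2$ are split.*

*Proof.* Put $r=ab$, so that $r^7=1$ and $b^{-1}=r^{-1}a$. Thus $r^iar^j$ is conjugate to $b^{-1}$ whenever $i+j\equiv-1\pmod 7$.

The relation $b^3=1$ gives $rar=ar^{-1}a$ and $r^{-1}ar^{-1}=ara$. The image of $g$ is therefore
$$\bar g=abab^{-1}=r\,ar^{-1}a=r^2ar.$$
Writing $\sim$ for conjugacy, we obtain
$$\bar g^2=r^2ar^3ar\sim(r^3ar^3)\,a,$$
$$\bar g\sim r^3a=r^{-4}a\sim r^{-3}ar^{-1}=(r^{-2}ar)\,a.$$
Both factors in parentheses are conjugate to $b^{-1}$. ∎

## 3. Dissolving

**Proposition 3.1.** *Let $\gamma\in\pi$ be split. Then both surgeries on $S^1\times\Sigma$ along a circle of class $t\gamma$ are diffeomorphic to $S^4$.*

We will show that, after the surgery, the torus $S^1\times F_3$ can be reglued with multiplicity one without changing the manifold. The tool is the following lemma.

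**Lemma 3.2.** *Let $Z$ be a compact 4-manifold with $\partial Z=T^3$. Let $D\subset Z$ be a properly embedded disc whose boundary is a linear circle of class $d$. Suppose that the constant framing of $\partial D$ in $T^3$ extends over $D$. Let $\varphi:H_1(T^3)\to\mathbb Z$ be surjective with $\varphi(d)=0$. Then some diffeomorphism of $Z$ acts on $H_1(T^3)$ by*
$$z\longmapsto z-2\varphi(z)\,d.$$

*Proof.* Choose linear coordinates $(\theta_1,\theta_2,\theta_3)$ on $T^3$ so that $\partial D$ is a $\theta_1$-circle and $\varphi$ is the degree in $\theta_3$.

By the framing hypothesis, a neighbourhood of $\partial Z\cup D$ is a collar $T^3\times I$ with a handle $D^2\times J_2\times J_3$ attached by the product map. Here $J_i$ is an interval in the $\theta_i$-circle. This neighbourhood contains $R\times J_3$, where
$$R=(T^2\times I)\cup(D^2\times J_2)$$
is a solid torus minus an open ball. The set $R\times J_3$ meets $\partial Z$ in $T^2\times J_3$.

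Rotation in $\theta_1$ defines a circle action on $R$. On the boundary sphere it is the standard rotation. Let $\rho_s$, for $s\in J_3$, be the loop of diffeomorphisms that makes two full negative turns and is the identity near the ends of $J_3$.

On the boundary sphere this loop is null-homotopic in $SO(3)$. We may therefore alter $\rho_s$ in a collar of that sphere so that it is the identity near the sphere. The map $(y,s)\mapsto(\rho_s(y),s)$ then extends by the identity to $Z$, and it acts on $H_1(T^3)$ as stated. ∎

*Proof of Proposition 3.1.* Let $H$ be either surgery.

**Step 1: $H$ is simply connected.** The quotient of $\pi_1H$ by the central elements $t$ and $h$ is $\Gamma/\langle\!\langle\bar\gamma\rangle\!\rangle$. In this quotient $a$ is conjugate to $b$, so both are trivial. Hence $\pi_1H$ is abelian. It is trivial because $t\gamma$ generates $H_1(S^1\times\Sigma)$.

**Step 2: notation.** Put $\Sigma_0=\Sigma\setminus\nu(F_3)$ and $U=S^1\times\Sigma_0$. For a primitive class $z\in H_1(\partial U)$, let $U(z)$ be the filling by $T^2\times D^2$ with meridian $z$. Its diffeomorphism type depends only on $z$.

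Let $f$ be the loop $F_2$, oriented so that $f^2=h$. Let $q\subset\partial\Sigma_0$ be a section of the Seifert fibration, oriented so that its image in $\Gamma$ is conjugate to $b^{-1}$.

The map $\pi_1\Sigma_0\to\pi$ is onto and $\gamma$ is split. So $\gamma$ is conjugate to $q\,\alpha f\alpha^{-1}h^j$ for some integer $j$ and some path $\alpha$ in $\Sigma_0$ from the boundary to $F_2$. Replacing the section $q$ by $qh^j$, we may take $j=0$.

In $H_1(\partial U)$, which has basis $t,q,h$, put
$$u=t+q,\qquad d=2u+h.$$
Then $t\gamma$ is represented by the loop $u\cdot\alpha f\alpha^{-1}$ in $U$. Moreover $S^1\times\Sigma=U(m)$, where $m=3q+eh$ and $\gcd(3,e)=1$.

**Step 3: a punctured Klein bottle.** Write $U=U_0\cup(\partial U\times I)$, where the second piece is an invariant collar, and regard $\alpha$ as a path in $U_0$. The orbit space of the Seifert action on $U_0$ is $S^1\times\Delta$, where $\Delta$ is a disc with cone points of orders 2 and 7.

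This orbit space is 3-dimensional. We may therefore homotope $\alpha$, fixing its endpoints, so that it projects to an embedded arc with these properties:

- it meets the boundary only at its initial point, and does so perpendicularly;
- it meets the two singular circles only at its final point, near which it is a radial segment in $\{\mathrm{pt}\}\times\Delta$.

The union of the orbits through $\alpha$ is then a smoothly embedded Möbius band $B_0$. Its core is $f$, and its boundary is a regular orbit.

Let $T\subset\partial U_0$ be the linear torus that contains $\partial B_0$ and is spanned by $u$ and $h$. Identify $T$ with $\mathbb R^2/\mathbb Z^2$ so that $u=(1,0)$, $h=(0,1)$, and $\alpha$ starts at the origin. The arc
$$\delta(s)=(s,s/2),\qquad 0\le s\le1,$$
joins the points $(0,0)$ and $(0,\tfrac12)$ of $\partial B_0$. It leaves and returns on opposite sides of $\partial B_0$.

Band surgery on $\partial B_0$ along $\delta$ in $T$ gives a single curve. If the band has vertical half-width $\varepsilon$, a lift of this curve to $\mathbb R^2$ passes successively through
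$$(0,\varepsilon),\quad(1,\tfrac12+\varepsilon),\quad(1,1-\varepsilon),\quad(2,\tfrac32-\varepsilon),\quad(2,1+\varepsilon).$$
Its class is therefore $2u+h=d$.

Let $P\subset T\times I$ be the trace of this band surgery, followed by an isotopy to a linear circle. Put $B=B_0\cup P$. This properly embedded surface is non-orientable, has connected boundary and has Euler characteristic $-1$. It is thus a punctured Klein bottle.

Let $\alpha'$ be the translate of $\alpha$ by half a turn of the Seifert action. It runs from $(0,\frac12)$ to the endpoint of $\alpha$. Hence
$$\kappa=\delta\cdot\alpha'\cdot\alpha^{-1}$$
is a simple closed curve in $B$, where $\delta$ now denotes the core of the band.

Let $\eta$ be the half-orbit from $(0,0)$ to $(0,\frac12)$. Then $\delta\eta^{-1}\simeq u$, and sweeping $\alpha$ through half a turn gives $\eta\alpha'\simeq\alpha f$. Consequently
$$\kappa\simeq(\delta\eta^{-1})\cdot(\alpha f\alpha^{-1})\simeq u\cdot\alpha f\alpha^{-1}.$$
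So $\kappa$ represents $t\gamma$, and we may take it to be the surgery circle.

Both loops in parentheses reverse the orientation of $B$, so $\kappa$ is two-sided in $B$. It crosses the cocore of the band once, so it is non-separating.

Finally, the constant field $\partial_t$ along $\partial B$ extends to a nowhere-zero normal field on $B$. On $P$ use $\partial_t$, which is transverse to $T\times I$. Near the core of $B_0$ use $\partial_t$ again. The rest of $B_0$ is an annulus of free orbits over an interval. Extend the field without zeros along that interval, and then spread it by the circle action.

**Step 4: a framed disc.** Since $\kappa$ is two-sided, it has a tubular neighbourhood $S^1\times D^3$ that meets $B$ in $S^1\times D^1$. Either framing of $\kappa$ can be realized in this way, because rotation about $D^1$ generates $\pi_1SO(3)$.

Let $U_\kappa$ be the surgery on $U$ with the framing that gives $H$. It contains the surface
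$$D=\big(B\setminus(S^1\times \operatorname{int}D^1)\big)\cup\big(D^2\times\partial D^1\big).$$
Cutting $B$ along $\kappa$ gives a pair of pants, so $D$ is an embedded disc. Its boundary has class $d$.

Choose a generic normal field on $B$ that equals $\partial_t$ on $\partial B$ and is a nonzero constant on $S^1\times D^1$. The orientation of $U$ gives signs to its zeros. Their sum is the relative normal Euler number of $B$, which is zero by Step 3.

This field extends without zeros over $D^2\times\partial D^1$. So the relative normal Euler number of $D$ is also zero. In other words, the constant framing of $\partial D$ extends over $D$.

**Step 5: changing the filling.** Choose integers $x,y$ with $3x+2ey=1$, and define
$$\varphi(q)=x,\qquad\varphi(h)=2y,\qquad\varphi(t)=-x-y.$$
Then $\varphi(d)=0$ and $\varphi(m)=1$. By Lemma 3.2,
$$H=U_\kappa(m)\cong U_\kappa(m'),\qquad m'=m-2d=-q+(e-2)h-4t.$$
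Thus $H$ is a surgery on $U(m')$ along $\kappa$.

**Step 6: identifying $U(m')$.** The classes $t,h,m'$ form a basis of $H_1(\partial U)$. Hence the action of the circle $t$ extends freely over $U(m')$. The quotient is the Dehn filling of $\Sigma_0$ along $-q+(e-2)h$. This is Seifert fibred over $S^2(2,7)$, so it is a lens space $S^3/C$ with $C$ finite cyclic, possibly trivial.

The quotient of $\pi_1U(m')$ by the central elements $t,h$ is $\pi_1^{\rm orb}S^2(2,7)=1$. So $\pi_1U(m')$ is abelian. By Step 1 it is generated by $\kappa$.

Every principal circle bundle over $S^3/C$ is flat. Hence $U(m')=(S^1\times S^3)/C$, where $C$ acts on $S^1$ through a character $\chi$. This manifold fibres over a circle with fibre $S^3/\ker\chi$. Since its fundamental group is cyclic, $\ker\chi$ is trivial.

So $U(m')$ is the mapping torus of an element of $SO(4)$, that is, $U(m')\cong S^1\times S^3$. The circle $\kappa$ generates its fundamental group and is therefore isotopic to $S^1\times\{\mathrm{pt}\}$. Both surgeries on this circle give $S^4$. ∎

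## 4. Grafting along a circle

Let $c$ be an oriented embedded circle in the interior of a 4-manifold $X$. Choose framings of $c$ and $w$. The *graft* of $X$ along $c$ is
$$X'=(X\setminus\nu(c))\cup_{S^1\times S^2}E,$$
where the gluing identifies $c$ with $w$ and is compatible with orientations.

**Proposition 4.1.** *Let $X$ be compact and connected with finite fundamental group. Suppose that $c$ has order $k\in\{2,4\}$ in $\pi_1X$. Then:*

1. *the map $\pi_1X=\pi_1(X\setminus\nu(c))\to\pi_1X'$ is an isomorphism;*
2. *the universal covers of $X$ and $X'$ are diffeomorphic relative to the boundary;*
3. *$X$ and $X'$ are homeomorphic relative to the boundary.*

*Proof.* (1) By van Kampen's theorem, $\pi_1X'$ is the free product of $\pi_1X$ and $\pi_1M$ modulo the relation $c=w$. In particular $w^k=1$ in $\pi_1X'$.

By (2.1), Lemma 2.1 and Proposition 3.1, $w^k$ normally generates $\pi_1M_k$. Hence $\pi$ dies in $\pi_1X'$. Since $\pi_1M/\pi$ is infinite cyclic and generated by $w$, the claim follows.

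(2) The image of $\pi_1E$ in $\pi_1X'$ is cyclic of order $k$. So $\widetilde{X'}$ is obtained from $\widetilde X$ by replacing a neighbourhood of each component of the preimage of $c$ with $E_k$.

Since $\widetilde X$ is simply connected, these components are isotopic to round circles in disjoint interior balls. The exterior of a round circle in $S^4$ is $D^2\times S^2$. Each replacement is therefore a connected sum with $E_k\cup(D^2\times S^2)$. This is one of the two surgeries on $M_k$ along $w^k$, so it is $S^4$ by Proposition 3.1.

(3) We use Freedman's theorems [FQ]. The homology sphere $\Sigma$ bounds a contractible topological 4-manifold $A$. The homotopy sphere
$$A\cup_{\rm id}(\Sigma\times I)\cup_\tau A$$
is homeomorphic to $\partial D^5$. Identifying the two copies of $A$ in $\partial D^5$ turns $D^5$ into a topological 5-manifold $V$. It has $\partial V=M$, and the inclusion $w\hookrightarrow V$ is a homotopy equivalence.

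Glue $V$ to $X\times I$ along the closed tubular neighbourhoods of $w$ and $c\times\{1\}$. The result $Q$ is a cobordism from $X$ to $X'$ that is a product over $\partial X$.

The inclusion $X\hookrightarrow Q$ is a homotopy equivalence. Its torsion comes from $\mathrm{Wh}(\mathbb Z)=0$, so it vanishes. By (1), the inclusion $X'\hookrightarrow Q$ is an isomorphism on fundamental groups. By Poincaré–Lefschetz duality it is then a homotopy equivalence.

Thus $Q$ is a topological s-cobordism with finite fundamental group. It is a product relative to $\partial X\times I$ by [FQ, Theorem 7.1A]. ∎

## 5. The real Seiberg–Witten degree

A *real spin manifold* is a compact connected 4-manifold $Z$ with an orientation-preserving involution $\iota$ and a spin structure to which $\iota$ lifts with square $-1$. The involution may be free. Composing the lift with the quaternionic structure on spinors gives a Real spin$^c$ structure in the sense of [Mi] and [Ba].

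Write $H^*(Z)^-$ for the $(-1)$-eigenspace of $\iota$ on real cohomology. Write $b_+^-(Z)$ for the dimension of a maximal positive definite subspace of $H^2(Z)^-$. Call $Z$ *balanced* if
$$H^1(Z)^-=0,\qquad b_+^-(Z)=-\operatorname{sign}(Z)/8.$$

For closed balanced $Z$, the real Bauer–Furuta invariant is a stable map between spheres of equal dimension. The absolute value of its degree is an invariant of the real spin manifold, which we denote by $\deg Z$. We use the following four results.

**(F1)** [Ba, §1.2, items 1 and 6]. If $Z$ is closed and balanced with $b_+^-=0$, then $\deg Z$ is odd. If in addition $\iota$ preserves a metric of positive scalar curvature, then $\deg Z=1$.

**(F2)** [Ba, §1.2, items 4 and 6]. If $Z$ is closed and balanced with $b_+^-=2$, then $\deg Z\equiv2\pmod 4$. This is needed only for Theorem C.

**(F3)** [Mi, Theorem 4.32, with $k=2$, $\alpha=0$]. The double cover of $S^4$ branched along the 2-twist spin of $P(-2,3,7)$ has degree 3.

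**(F4)** [Mi, Theorem 2.12]. Let $Z=Z_0\cup_NZ_1$ be an invariant decomposition into connected pieces along a connected 3-manifold. Suppose that $H^1(\,\cdot\,)^-$ vanishes for $Z$, $Z_0$, $Z_1$ and $N$. Then the real Bauer–Furuta invariant of $Z$ is the smash product of the relative invariants of $Z_0$ and $Z_1$, followed by the duality pairing of the real Floer spectra of $N$ and $-N$.

We apply (F4) only to $N=S^1\times S^2$ with the involution $(z,x)\mapsto(-z,x)$. Exactly one spin structure on $N$ has lifts of square $-1$, namely the one that bounds $D^2\times S^2$. So real spin manifolds can always be glued along $N$, after changing the sign of one lift if necessary.

We have $H^*(N)^-=0$, and $N$ has an invariant metric of positive scalar curvature. Hence the only real monopole on $N$ is the nondegenerate reducible, and the real Floer spectrum is a sphere. Its grading shift is zero, since the product metric bounds an invariant positive scalar curvature metric on $S^1\times D^3$.

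A balanced piece with boundary $\pm N$ therefore has a degree. For two such pieces, (F4) reads
$$\deg(Z_0\cup_NZ_1)=\deg Z_0\cdot\deg Z_1. \tag{5.1}$$
The union is balanced, by Mayer–Vietoris and additivity of the signature.

The union $(S^1\times D^3)\cup_N(D^2\times S^2)$ is $S^4$ with a linear involution. So (F1) and (5.1) give, for either orientation,
$$\deg(S^1\times D^3)=\deg(D^2\times S^2)=1. \tag{5.2}$$

**Lemma 5.1.** *Let $X$ be closed, and let $\hat X\to X$ be a connected double cover. Suppose that $\hat X$ has a balanced real spin structure for the deck involution. Let $c\subset X$ be a circle with connected preimage $\hat c$, and let $X'$ be the graft along $c$. Then the double cover*
$$\hat X'=(\hat X\setminus\nu(\hat c))\cup E_2$$
*of $X'$ has a balanced real spin structure with $\deg\hat X'=3\deg\hat X$.*

*Proof.* The manifold $M_2=S^1\times\Sigma$ has two spin structures. Both spin structures of $M$ pull back to the same one. The other is also preserved by the deck involution but does not descend, so it is real. It is balanced because $H^*(M_2)^-=0$ and the signature is zero.

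By Zeeman's theorem [Ze], $M\setminus\nu(\mu)$ is the exterior of the 2-twist spin of $P(-2,3,7)$. The manifold in (F3) is therefore obtained from $M_2$ by equivariantly replacing $S^1\times D^3$ with $D^2\times S^2$. By (5.1) and (5.2), $\deg M_2=3$. This step is also a case of [MPT, Proposition 7.3]. The orientation is immaterial, since $s\mapsto-s$ induces an orientation-reversing diffeomorphism of $M$.

Applying (5.1) and (5.2) twice more gives
$$\deg E_2=\deg M_2=3,\qquad \deg(\hat X\setminus\nu(\hat c))=\deg\hat X.$$
A final application of (5.1) proves the lemma. ∎

## 6. Proofs of the theorems

Let $Y=S^3/G$ with $4\mid|G|$. The only involution in $SO(4)$ that acts freely on $S^3$ is $-1$. So a subgroup $C\subset G$ of order 4 is cyclic. Fix such a subgroup and a generator $\zeta$.

For $n\ge1$, choose $n$ disjoint circles of class $\zeta$ in the interior of $Y\times I$. Let $W_n$ be the result of grafting along all of them. By Proposition 4.1, applied $n$ times, $W_n$ satisfies parts (1) and (2) of Theorem A.

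Let $X_n$ be the closed manifold obtained by identifying the two ends of $W_n$ by the identity.

**Lemma 6.1.** *There is a tower of connected coverings $Z_n\to Z_n/\iota\to X_n$, of degrees $2$ and $|G|/4$, such that $b_2(Z_n)=0$ and $(Z_n,\iota)$ has a balanced real spin structure whose degree is an odd multiple of $3^n$.*

*Proof.* Put $L=S^3/C$, and start with the tower
$$S^1\times\mathbb{RP}^3\longrightarrow S^1\times L\longrightarrow S^1\times Y.$$
The two spin structures of $L$ pull back to the same spin structure on $\mathbb{RP}^3$. The other spin structure on $\mathbb{RP}^3$ is invariant and does not descend. Thus $S^1\times\mathbb{RP}^3$ has a real spin structure. It is balanced, since its anti-invariant cohomology and its signature vanish.

The subgroup $\mathbb Z\times C$ of $\pi_1X_n=\mathbb Z\times G$ determines a cover $X_n^C$. We describe it in terms of the preimages in $S^1\times L$ of the $n$ grafting circles.

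Each component of these preimages covers its image with some degree $k\in\{1,2,4\}$. It represents an element of $C$ that is conjugate in $G$ to $\zeta^k$, and so has order $4/k$. We obtain $X_n^C$ by replacing a neighbourhood of each component with the corresponding $E_k$. Since $\zeta\in C$, at least $n$ components have $k=1$.

First make only the replacements with $k=2$ or $4$. Each of these circles has two preimages in $S^1\times\mathbb{RP}^3$, which the involution exchanges. Replace their neighbourhoods with two exchanged copies of $E_k$, and call the resulting manifold $Z^\flat$.

Both spin structures on $\partial E_k$ extend over $E_k$. Extend the given spin structure over one copy in each pair, and use the lift of the involution to transport it to the other. This makes $Z^\flat$ a real spin manifold.

Since $E_k$ is a homology $S^1\times D^3$, the cohomology and the action of the involution on it are unchanged. So $Z^\flat$ is balanced with $b_2=0$. By (F1), $\deg Z^\flat$ is odd.

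Each remaining circle has $k=1$ and generates $C$, so its preimage in $Z^\flat$ is connected. By Lemma 5.1, grafting along it multiplies the degree by 3, and it does not change $b_2$. Making all these grafts gives the required double cover $Z_n$ of $X_n^C$. ∎

For a closed 4-manifold $X$, consider all towers of connected coverings $Z\to Z/\iota\to X$ of degrees $2$ and $|G|/4$ with $b_2(Z)=0$. Let $\mathcal D(X)$ be the set of degrees of all balanced real spin structures on all such $(Z,\iota)$, with either orientation.

There are finitely many such towers and spin structures, so $\mathcal D(X)$ is a finite set. It is a diffeomorphism invariant, and it has two further properties:

- If $X$ admits a metric of positive scalar curvature, then $\mathcal D(X)\subset\{1\}$, by (F1).
- $\mathcal D(X_n)$ contains an integer that is at least $3^n$, by Lemma 6.1.

### Proof of Theorem A

For a cobordism $W$ from $Y$ to $Y$, let $\mathcal D(W)$ be the union of the sets $\mathcal D(X)$ over all oriented manifolds $X$ obtained by gluing together the two ends of $W$.

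Every diffeomorphism of $Y$ is isotopic to an isometry, and $\pi_0\mathrm{Diff}(Y)$ is finite [Mc]. Hence $\mathcal D(W)$ is a finite set. It depends only on the diffeomorphism type of $W$, with no boundary marking.

Every closed manifold obtained in this way from $Y\times I$ is the mapping torus of an isometry, so it has positive scalar curvature. Therefore $\mathcal D(Y\times I)\subset\{1\}$.

On the other hand, $\max\mathcal D(W_n)\ge3^n$. So no $W_n$ is diffeomorphic to $Y\times I$, and the $W_n$ represent infinitely many diffeomorphism types. ∎

### Proof of Theorem B

We prove (2) first. By parts (1) and (2) of Theorem A, $X_n$ is homeomorphic to $S^1\times Y$, and its $G$-cover is diffeomorphic to $S^1\times S^3$. The two properties of $\mathcal D$ show that no $X_n$ admits positive scalar curvature, and that the $X_n$ represent infinitely many diffeomorphism types.

For (1), cap both ends of $\widetilde W_n$ with balls carrying the linear $G$-action. By Theorem A(2), the result is the standard $S^4$. It carries a smooth $G$-action that fixes two points and is free elsewhere.

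A homeomorphism $W_n\to Y\times I$ relative to the boundary lifts to an equivariant homeomorphism of universal covers. Coning at the two ends gives a topological conjugacy with the linear action.

By uniqueness of invariant tubular neighbourhoods, the action determines $W_n$ up to diffeomorphism: remove invariant balls about the fixed points and take the quotient. This does not change if the action is composed with an automorphism of $G$. Hence Theorem A gives infinitely many inequivalent actions.

Suppose that one of these actions preserved a metric of positive scalar curvature. Equivariant surgery on the two fixed points has codimension 4, so it preserves the existence of an invariant metric of positive scalar curvature [BB]. The surgered action is free, with quotient $X_n$. This contradicts (2). ∎

### Proof of Theorem C

Let $S_0$ be the Enriques surface. Let $S_n$ be obtained from it by grafting along $n$ disjoint circles that generate $\pi_1S_0=\mathbb Z/2$. By Proposition 4.1, $S_n$ is homeomorphic to $S_0$, and its double cover $\hat S_n$ is the standard $K3$ surface.

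Since $S_0$ is not spin, the unique spin structure on $\hat S_0$ is real. It is balanced, because
$$b_+^-=3-1=2=-\operatorname{sign}(K3)/8.$$
By Lemma 5.1 and (F2),
$$\deg\hat S_n=3^n\deg\hat S_0\ne0.$$
Any diffeomorphism $S_n\to S_{n'}$ preserves orientation, since the signature is nonzero. It then lifts to an isomorphism of real spin manifolds. So the $S_n$ are pairwise non-diffeomorphic.

Finally, an Einstein metric on $S_n$ lifts to a hyperkähler metric on $K3$ [Hi]. Since $b_+(S_n)=1$, a nonzero parallel self-dual form descends to $S_n$. Thus $S_n$ is a complex surface doubly covered by a $K3$ surface, that is, an Enriques surface. All Enriques surfaces are diffeomorphic [BHPV], so $n=0$. ∎
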